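\documentclass{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\A}{\mathbb{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fj}{\mathfrak{j}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\bs}{\backslash}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\pol}{pol}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\title[Cusp Forms on Loop Groups]{On the Classification of Cusp Forms on Arithmetic Quotients of Loop Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
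We decompose the space of square integrable functions on the arithmetic quotient of a loop group over a number field. The whole space, and in particular every cusp form, is generated by explicit series built from cusp forms on finite-dimensional reductive groups and their double covers. The summands are indexed by polar parts of elements of the loop algebra, and the Eisenstein series account for the polar part zero.
\end{abstract}
\maketitle

\begin{center}
\textsc{Introduction}
\end{center}

\medskip

In [L], Langlands divides the square integrable functions on an arithmetic quotient of a reductive group into two parts. The first is generated by Eisenstein series. The second consists of the cusp forms, for which there is no general construction. Garland carried the theory of Eisenstein series over to loop groups ([R], [AC], [MS]; see [Li] for number fields). In [G] he attached such series to cusp forms on the Levi factors of maximal parabolic subgroups. Using a lemma of Shahidi ([S]), he found cases in which their constant terms and inner products consist of a single term, and series of this kind were later shown to be entire ([GMP]). He also proposed, under the name of a ``Bott principle'', that the loop theory and the finite-dimensional theory be studied by comparison with one another.

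Much less has been known about cusp forms on the loop group itself. The first non-zero examples were obtained by Liu and Zhu ([LZ]), by theta lifting to the loop group of $SL_2$. They remark that a spectral theory for loop groups seems out of reach. We know of no earlier description of the space of all cusp forms, and of no example on an exceptional loop group.

In the present paper we give such a description, for every split simply connected group $G$ and every number field $F$. As in [G], our functions are spherical at all places. Let $X$ be the arithmetic quotient of the loop group (\S1), and let $k=F((t))$. Call an element $\beta$ of the Lie algebra of $G$ over $k$ \emph{polar} if it is semisimple and the eigenvalues of $\ad\beta$, written as Puiseux series, involve only negative powers of $t$. To $\beta$ and a suitable point $x$ of the building of $G(k)$ we attach a finite-dimensional reductive $F$-group $M$, a symplectic representation $W$ of $M$, a Fourier coefficient $f\mapsto f_{x,\beta}$, and a family of Poincar\'e series. Let $L^2_\beta$ be the closed span of these series, as $x$ varies. We prove three things.

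\emph{First} (Theorem 4.3), there are orthogonal decompositions
\[
L^2(X)=\bigoplus_{\beta}L^2_\beta,\qquad L^2_{\rm cusp}(X)=\bigoplus_{\beta\neq0}L^2_\beta ,
\]
over the conjugacy classes of polar elements. \emph{Second} (Theorem 6.3(a)), $L^2_\beta$ is spanned by the series formed from a cusp form on a cover of $M$ and a theta function of $W$. \emph{Third} (Theorem 6.3(b)), if the connected center of $M$ is anisotropic, then forming the series is an isometry, and its inverse is $f\mapsto f_{x,\beta}$.

Thus every cusp form on a loop group is assembled from cusp forms on finite-dimensional groups. This is a Bott principle in a precise sense. The cuspidal Eisenstein series of [G] correspond to $\beta=0$ and $x$ a vertex, where the third statement is the one-term inner product formula. Examples are given in \S7. They include non-zero cusp forms for every $G$, in particular for affine $E_8$. We do not obtain the continuation of new $L$-functions that motivated [G]; \S7 also says what remains open.

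The guiding idea is to treat $G(k)$ as a $p$-adic group whose residue field is $F$, with Fourier coefficients in the role of types. Much of the algebra is adapted from that theory. Our groups are those of Yu ([Yu]). Lemma 3.2 is of a kind used by Adler and by Kim and Murnaghan ([Ad], [KM]). The minimization in \S4 follows the pattern of Moy and Prasad ([MP]) and of Fintzen's proof ([Fi]) of Kim's exhaustion theorem ([Ki]). The partition of a loop algebra by polar data is due to Ng\^o and Yun ([NY]), and local analogues in characteristic zero appear in [BS] and [Ya]. The closest global results we know are the orbit decompositions for square-zero thickenings of curves over finite fields ([BKP], [Wo]). In our situation there is no locally compact group acting on $L^2(X)$. We replace it by the adelic orbit method (\S2) and a Gaussian estimate (Lemma 1.2).

\section{The Setting}

Let $\A$ be the adele ring of $F$, and fix a non-trivial character $\psi$ of $F\bs\A$. For a pro-algebraic $F$-group $N$, we let $N(\A)$ be the projective limit of the adelic points of its finite-dimensional quotients, and we put $[N]=N(F)\bs N(\A)$. If $N$ is pro-unipotent, then $[N]$ is compact, and we give it the invariant probability measure. The letter $C$ denotes constants which may change from line to line.

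Let $G$ be split, simple and simply connected, with split maximal torus $T$. Let $\g$ be its Lie algebra over $k=F((t))$. Let $\hat G$ be the complete affine Kac-Moody group, a central extension of $G((t))$ by $\mathbb G_m$, and put $\Gamma=\hat G(F)$. We write $\gamma\xi$ for the adjoint action of $\Gamma$ on $\g$.

We use the following facts from [LG] and [Li]. Let $\hat B=\hat T\hat U$ be the Borel subgroup. A proper parabolic subgroup $\hat P\supseteq\hat B$ is pro-algebraic, with finite-dimensional Levi factor $L$ and pro-unipotent radical $\hat U_P$. The groups $\hat P(F)$ generate $\Gamma$. At each place $v$ one has $\hat G(F_v)=\hat B(F_v)K_v$, where $K_v$ is the group of integral points or the unitary form. The group $K_v\cap\hat P(F_v)$ is compact, and $K_v\cap L(F_v)$ gives an Iwasawa decomposition of $L(F_v)$.

Fix $\tau>0$, and let $D$ be the degree operator. Let $\eta_v=\exp(\tau D/[F:\mathbb Q])$ at the infinite places and $\eta_v=1$ at the finite ones. Put
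\[
y_0=(\eta_vK_v)_v,\qquad Y=\hat B(\A)y_0\subseteq\prod_v\hat G(F_v)\eta_v/K_v .
\]
By the Iwasawa decomposition of $L(\A)$ we have $Y=\hat P(\A)y_0$ for every $\hat P$, with compact stabilizer $K_P$. Hence $\Gamma$ acts on $Y$, and we set $X=\Gamma\bs Y$. For $F=\mathbb Q$ this is the arithmetic quotient of [G], up to isogeny and the inversion $g\mapsto g^{-1}$.

Let $\B$ be the building of $G(k)$. For $x$ in the standard apartment $X_*(T)\otimes\mathbb R$, let $\g_{x,s}$ be the closed $F$-span of the spaces $t^m\g_\alpha$ with $\alpha(x)+m\ge s$, where $\alpha$ is a root or $0$ and $\g_\alpha$ is the weight space over $F$. Define $\g_{x,s+}$ by strict inequality, and extend both definitions to $\B$ by conjugation. Any two points of $\B$ lie in a conjugate of the standard apartment, and every point is conjugate to a point of a fixed closed alcove. The stabilizers $\hat P_x$ are the proper parabolic subgroups, and the radical of $\hat P_x$ is $\hat U_x=\exp\g_{x,0+}$. With $(\ ,\ )$ the Killing form, put
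\[
\langle\xi,Z\rangle=\operatorname{Res}_{t=0}\,(\xi,Z)\,dt/t .
\]
This identifies $\g$ with its continuous dual over $F$, and $\g_{x,s}^\perp=\g_{x,(-s)+}$.

Put $\gr^s_x=\g_{x,s}/\g_{x,s+}$. Setting $t=1$ makes $\bar\g_x=\bigoplus_{s\in\mathbb R/\mathbb Z}\gr^s_x$ a graded simple Lie algebra over $F$. Its degree zero part is the Lie algebra of the reductive group $G_x=\hat P_x/\mathbb G_m\hat U_x$. An $F$-cocharacter $\lambda$ of $G_x$ gives a direction in an apartment through $x$. If $s$ ranges over a set which is finite modulo $\mathbb Z$, and $z=x+\epsilon\lambda$ with $\epsilon>0$ small, then
\begin{equation}
\g_{z,s}/\g_{x,s+}=\gr_x^s(\lambda\ge0),\qquad \g_{z,s+}/\g_{x,s+}=\gr_x^s(\lambda>0).\tag{1.1}
\end{equation}
The right sides are the sums of the indicated weight spaces of $\lambda$.

Let $\mathcal N$ be the set of groups $N=\exp\n$, where $\n$ is an open $F$-subalgebra of some $\g_{x,0+}$. Such a group has no algebraic characters, so its lift to $\hat G$ does not depend on $x$. It is conjugate into $\hat U$, so $N(\A)$ acts on $Y$. The set $\mathcal N$ is stable under conjugation and finite intersection.

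\begin{lemma}
There are measures on the spaces $N(F)\bs Y$, $N\in\mathcal N$, which are permuted by $\Gamma$ and satisfy, for $f\ge0$ and $N'\subseteq N$,
\begin{align}
\int_{N'(F)\bs Y}f&=\int_{N(F)\bs Y}\ \sum_{\gamma\in N'(F)\bs N(F)}f(\gamma y)\,dy,\tag{1.2}\\
\int_{N(F)\bs Y}f&=\int_{N(F)\bs Y}\int_{[N]}f(ny)\,dn\,dy.\tag{1.3}
\end{align}
\end{lemma}

\begin{proof}
For $N\subseteq\hat U$ we use Garland's measure
\[
\int_{\hat T(\A)}\int_{N(F)\bs\hat U(\A)}f(uay_0)\,|a|^{-2\rho}\,du\,da ,
\]
where $du$ is the invariant measure lifting that of $[\hat U]$, and $\rho$ takes the value $1$ on every simple coroot. Then (1.2) and (1.3) are clear. If $N\subseteq\hat U_P$, the Iwasawa integration formula for $L(\A)$ turns this integral into a constant multiple of
\begin{equation}
\int_{L(\A)}\int_{N(F)\bs\hat U_P(\A)}f(uly_0)\,|l|^{-2(\rho-\rho_L)}\,du\,dl .\tag{1.4}
\end{equation}
Here $2(\rho-\rho_L)$ is a character of $L$. By the product formula, (1.4) is compatible with translation by $\hat P(F)$. Any $\gamma\in\Gamma$ is a product of elements of the groups $\hat P(F)$, so it carries the measure for $N$ to the measure for $\gamma N\gamma^{-1}$ once $N$ is small enough. By (1.2) the same holds whenever both groups lie in $\hat U$. We may therefore define the remaining measures by conjugation.
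\end{proof}

Fix $\hat P\supseteq\hat B$ and a subgroup $N\in\mathcal N$ of $\hat U_P$ which is normal in $\hat P$. Put $\mathsf P=\hat P/N$. Let $|p|$ be the logarithm of a height on $\mathsf P(\A)$, defined by an embedding in some $SL_n$ ([MW], I.2.2). For $R\geq1$ put
\[
Y_R=\{py_0: p\in\hat P(\A),\ |p|\le R\},\qquad e_R(y)=\sum_{\gamma\in N(F)\bs\Gamma}1_{Y_R}(\gamma y).
\]

\begin{lemma}
$\int_{N(F)\bs Y_R}e_R\le e^{CR^2}$.
\end{lemma}

\begin{proof}
For $y=uay_0$ put $\mathbf a(y)=\log|a|$. The group $\mathsf P(F)$ has at most $e^{CR}$ points with $|\gamma|\le CR$. So the sum of $1_{Y_R}(\gamma y)$ over $N(F)\bs\hat B(F)$ is at most $e^{CR}$, and it vanishes unless $|\mathbf a(y)|\le CR$. It is therefore at most $e^{CR}e^{3\rho(\mathbf a(y))}$. Consequently the integral is at most $e^{CR}$ times the supremum, over $|\mathbf a(y)|\le CR$, of
\[
\int_{[\hat U]}\sum_{\gamma\in\hat B(F)\bs\Gamma}e^{3\rho(\mathbf a(\gamma uy))}\,du=\sum_{w}c_w\,e^{\langle\rho+2w\rho,\ \mathbf a(y)+\tau D\rangle}.
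\]
This equality is the constant term formula of [R] and [Li], with $\rho(D)=0$. The sum is over the affine Weyl group, and $c_w$ is a product of $\ell(w)$ quotients of completed zeta values at integers $\geq2$, so that $c_w\le C^{\ell(w)}$. If $w$ has translation part $\mu$, its term is at most $\exp(CR(1+|\mu|)-c\tau|\mu|^2)$, with $c>0$. Summing over $\mu$ gives $e^{CR^2}$.
\end{proof}

By Lemma 1.2, the positive function $\sum_{R=1}^\infty e^{-R^3}1_{Y_R}$ has an almost everywhere finite sum over $N(F)\bs\Gamma$. So if $\Delta\subseteq\Gamma$ is a subgroup containing $N(F)$, there is a function $c\ge0$ on $N(F)\bs Y$ with $\sum_{\gamma\in N(F)\bs\Delta}c(\gamma y)=1$ almost everywhere. We define
\[
\int_{\Delta\bs Y}f=\int_{N(F)\bs Y}cf .
\]
Lemma 1.1, applied to each double coset, shows that this is independent of $c$ and $N$, and that (1.2) holds for any two such groups $\Delta'\subseteq\Delta$. In particular $L^2(X)$ is defined. Lemma 1.2 says that $\|e_R\|^2\le e^{CR^2}$, and so
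\begin{equation}
\int_{N(F)\bs Y_R}|f|\le\|f\|\,e^{CR^2},\qquad f\in L^2(X).\tag{1.5}
\end{equation}
Thus $f$ is locally integrable on every $N(F)\bs Y$. We call $f$ a \emph{cusp form} if its averages over all the $[\hat U_x]$ vanish. Equalities of functions are meant almost everywhere.

\section{Fourier Coefficients}

Let $N\in\mathcal N$. We say that $\xi\in\g$ is a \emph{character} of $\n$ if $\langle\xi,[\n,\n]\rangle=0$. In that case $\psi_\xi(\exp Z)=\psi(\langle\xi,Z\rangle)$ is a character of $N(\A)$ which is trivial on $N(F)$. For $f$ locally integrable on $N(F)\bs Y$, put
\[
f_{N,\xi}(y)=\int_{[N]}f(ny)\overline{\psi_\xi(n)}\,dn .
\]
An open subgroup $N'$ is joined to $N$ by a chain of subgroups, each normal in the next. Integrating in stages, we get
\begin{equation}
f_{N',\xi}=0\ \Longrightarrow\ f_{N,\xi}=0.\tag{2.1}
\end{equation}

For arbitrary $\xi$, a \emph{polarization} is an $F$-subalgebra $\fp\subseteq\n$ which is a maximal isotropic subspace for the form $\langle\xi,[\ ,\ ]\rangle$. It contains every ideal of $\n$ killed by $\xi$. So it is open, and we may work in a finite-dimensional quotient of $N$. Put $P=\exp\fp$.

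We use Moore's theorem ([Mo], Theorem 11, and [Fo]; restrict scalars to $\mathbb Q$). For finite-dimensional $N$, it states that the representation of $N(\A)$ induced from $(P(\A),\psi_\xi)$ is irreducible, that its class is independent of $\fp$, and that it occurs exactly once in $L^2([N])$. The embedding is summation over $P(F)\bs N(F)$, whose adjoint is $\varphi\mapsto\varphi_{P,\xi}$. Hence the vanishing of $\varphi_{P,\xi}$ does not depend on $\fp$. By convolution, the same is true for $\varphi\in L^1([N])$.

Now let $f\in L^2(X)$ be non-zero. Applying the above to the functions $n\mapsto f(ny)$, we see that the set
\[
S_N=\{\xi\in\g:\ f_{P,\xi}\neq0\text{ for a polarization $\fp\subseteq\n$ of }\xi\}
\]
is unchanged if ``a polarization'' is replaced by ``every polarization''. Clearly $S_N+\n^\perp=S_N$ and $\gamma S_N=S_{\gamma N\gamma^{-1}}$. A character $\xi$ of $\n$ lies in $S_N$ exactly when $f_{N,\xi}\ne0$.

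\begin{proposition}
If $N'\subseteq N$, then $S_{N'}=S_N+\n'^\perp$. Every $S_N$ is non-empty.
\end{proposition}

\begin{proof}
We may assume that $\n'$ is an ideal of codimension one. Given $\xi$, choose an open ideal of $\n$ which lies in $\n'$ and is killed by $\xi$. Complete it to a full flag of ideals $\n_i$ of $\n$ passing through $\n'$. Let $\fp$ be the sum of the radicals of $\langle\xi,[\ ,\ ]\rangle$ on all the $\n_i$, and let $\fp'$ be the same sum with $\n$ omitted. By Vergne's construction ([Di], 1.12.10), these are polarizations of $\xi$ in $\n$ and $\n'$. By maximality, $\fp'=\fp\cap\n'$.

Since $[\n,\n]\subseteq\n'$, the algebra $\fp$ is a polarization of $\xi+\zeta$ for every $\zeta\in\n'^\perp$. The group $[P/P']$ is trivial or equal to $F\bs\A$. Fourier expansion on it shows that $f_{P',\xi}\ne0$ if and only if $f_{P,\xi+\zeta}\neq0$ for some $\zeta\in\n'^\perp$. This is the first assertion.

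As $N'$ runs through a decreasing basis of open normal subgroups of $N$, the averages $f_{N',0}$ tend to $f$ locally in $L^1$. So $0\in S_{N'}$ for some $N'$, and then $S_N$ is non-empty.
\end{proof}

\section{Polar Elements}

The algebraic closure $\bar k$ of $k$ consists of Puiseux series. Put $p_r(\sum c_st^s)=c_{-r}t^{-r}$. This map is additive and commutes with the Galois group. So for $\xi\in\g$, the operator which acts by $p_r(c)$ on the generalized $c$-eigenspace of $\ad\xi$ is a derivation of $\g$ over $k$. It equals $\ad\xi_r$ for a unique $\xi_r\in\g$.

The map $\xi\mapsto\xi_r$ is $\Gamma$-equivariant, and it is additive on commuting elements. The element $\xi_r$ commutes with everything that commutes with $\xi$. It vanishes unless $r\in\frac1e\mathbb Z$, where $e=(\dim_k\g)!$. If $\xi\in\g_{x,-s}$, the eigenvalues of $\ad\xi$ have valuation $\ge-s$, so $\xi_r=0$ for $r>s$.

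Put $\pol(\xi)=\sum_{r>0}\xi_r$. The polar elements are those with $\pol(\beta)=\beta$. For polar $\beta$ put
\[
\B_\beta=\{x\in\B:\ \beta_r\in\g_{x,-r}\text{ for all }r\}.
\]
This set is convex. A \emph{datum} is a pair $\dd=(x,\beta)$ with $\beta$ polar and $x\in\B_\beta$.

Fix a datum. Let $\h=\g^0$ be the centralizer of $\beta$. For $r>0$, let $\g^r\subseteq\g$ be the $k$-form of the sum of the eigenspaces of $\ad\beta$ whose eigenvalues have valuation $-r$. Put $\fv=\bigoplus_{r>0}\g^r$. The decomposition $\g=\bigoplus_{r\ge0}\g^r$ is orthogonal, and
\[
[\g^r,\g^{r'}]\subseteq\g^{r'}\quad(r<r'),\qquad[\g^r,\g^r]\subseteq\bigoplus_{r''\le r}\g^{r''}.
\]
We write $\g^r_{x,s}=\g^r\cap\g_{x,s}$.

\begin{lemma}
We have $\g_{x,s}=\bigoplus_r\g^r_{x,s}$. For $r>0$, the map $\ad\beta:\g^r_{x,s}\to\g^r_{x,s-r}$ is bijective. The images $\bar\beta_r\in\gr_x^{-r}$ of the $\beta_r$ are commuting semisimple elements of $\bar\g_x$, and their centralizer is $\bar\h=\bigoplus_s\h_{x,s}/\h_{x,s+}$.
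\end{lemma}

\begin{proof}
Extend the filtration to $\g\otimes\bar k$. The commuting operators $t^r\ad\beta_r$ preserve it, and they are semisimple with eigenvalues in $\bar F$. Their joint spectral projectors are polynomials in them with coefficients in $\bar F$. These projectors therefore preserve the filtration, and induce the spectral projectors of the $\ad\bar\beta_r$. On each joint eigenspace $\ad\beta$ is a scalar. All the assertions follow.
\end{proof}

For real $u$ put
\[
\q(u)=\bigoplus_{r\ge0}\g^r_{x,u+r/2},\qquad\fl(u)=\bigoplus_{r\ge0}\g^r_{x,u-r/2},\qquad\fl=\fl(0).
\]
Then $\fl(u)=\q((-u)+)^\perp$, and $\ad\beta$ maps $\q(u)\cap\fv$ bijectively onto $\fl(u)\cap\fv$. With $\delta=1/2e$, the bracket relations give
\begin{equation}
[\q(u),\q(u')]\subseteq\q(u+u'),\qquad[\q(u)\cap\fv,\q(u')\cap\fv]\subseteq\q(u+u'+\delta).\tag{3.1}
\end{equation}
Define the subalgebras and groups
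\[
\fj^+=\q(0+),\quad\fj=\fj^++(\q(0)\cap\fv),\qquad J^+=\exp\fj^+,\quad J=\exp\fj .
\]
Both groups belong to $\mathcal N$, and $(\fj^+)^\perp=\fl$. Since $[\beta,\q(0)]\subseteq\fl$, we have $\langle\beta,[\q(0),\fj^+]\rangle=0$. So $\beta$ is a character of $\fj^+$. By Lemma 3.1, the form $\langle\beta,[\ ,\ ]\rangle$ is non-degenerate on $W=\fj/\fj^+$.

Let $\hat H_x$ be the stabilizer of $\beta$ in $\hat P_x$, and put
\[
Q=\hat H_xJ,\qquad\hat M=\hat H_x/\exp\h_{x,0+}=Q/J,\qquad M=\hat M/\mathbb G_m\subseteq G_x .
\]
The group $Q$ normalizes $J^+$ and fixes its character $\psi_\beta$. We have $Q(F)=\hat H_x(F)J(F)$, because pro-unipotent groups have trivial Galois cohomology. The Lie algebra of $M$ is the degree zero part of the graded Levi subalgebra $\bar\h$. So $M$ is reductive, though possibly disconnected.

\begin{lemma}
\emph{(a)} Every element of $\beta+\fl$ is conjugate under $J(F)$ to an element of $\beta+\h_{x,0}$. The latter elements have polar part $\beta$.

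\emph{(b)} Suppose $s\geq0$ and $\beta_r=0$ for $r\le s$. Then every element of $\beta+\g_{x,-s}$ is conjugate under $\hat U_x(F)$ to an element of $\beta+\h_{x,-s}$.
\end{lemma}

\begin{proof}
(a) Let $u\ge0$, $A\in\q(u)\cap\fv$ and $Z\in\fl$. Dualizing (3.1), we find that $[A,Z]\in\fl$, and that its $\fv$-component lies in $\fl(u+\delta)$.

Now let $\xi=\beta+Z$, where the $\fv$-component $Z_\fv$ of $Z$ lies in $\fl(u)$. Choose $A\in\q(u)\cap\fv$ with $[A,\beta]=-Z_\fv$. Then
\[
e^{\ad A}\xi=\beta+(Z-Z_\fv)+[A,Z^*]\qquad\text{for some }Z^*\in\fl .
\]
So $u$ has been increased by $\delta$. Starting from $u=0$, the iteration converges in $J(F)$. An element of $\h_{x,0}$ commutes with $\beta$ and has polar part $0$, which gives the last assertion.

(b) We may assume $\beta\ne0$. Let $r_0>s$ be the least $r$ with $\beta_r\neq0$. If $Z\in\g_{x,-s}$ and $Z_\fv\in\g_{x,u-s}$, the element $A$ lies in $\g_{x,u+r_0-s}$. The same iteration then increases $u$ by $r_0-s$ at each step.
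\end{proof}

\section{The Decomposition Theorem}

\begin{proposition}
Let $f\in L^2(X)$ be non-zero. Then $f_{J^+,\beta}\neq0$ for some datum $(x,\beta)$.
\end{proposition}

\begin{proof}
Write $S_x=S_{\hat U_x}$. By \S2, these sets are non-empty, stable under adding $\g_{x,0}$, and satisfy $\gamma S_x=S_{\gamma x}$. Moreover,
\begin{equation}
\g_{z,0}\subseteq\g_{x,0}\ \Longrightarrow\ S_x=S_z+\g_{x,0}.\tag{4.1}
\end{equation}
Call $(x,\beta,s)$ a \emph{state} if $(x,\beta)$ is a datum, $s\ge0$, $\beta_r=0$ for $r\le s$, and $S_x$ meets $\beta+\g_{x,-s}$. States exist: take $\beta=0$ and $s$ large. It suffices to find a state with $s=0$. Indeed, we then have $\beta\in S_x$, so $\beta\in S_{J^+}$ by Proposition 2.1, and $\beta$ is a character of $\fj^+$.

\emph{The infimum $s$ over all states is attained.} Take states $(x_n,\beta^{(n)},s_n)$ with $s_n\to s$. After conjugating, the $x_n$ lie in a fixed closed alcove, and we may assume $x_n\to x$. The affine roots take a discrete set of values at $x$. So for large $n$,
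\[
\g_{x_n,u}\subseteq\g_{x,u}\quad\text{for all }u\in\tfrac1e\mathbb Z,\qquad\g_{x_n,-s_n}\subseteq\g_{x,-s}.
\]
Hence $x\in\B_{\beta^{(n)}}$, and $S_{x_n}\subseteq S_x$ by (4.1). Thus $(x,\beta^{(n)},s)$ is a state.

\emph{The minimum is $0$.} Let $(x,\beta,s)$ be a state with $s>0$. By Lemma 3.2(b), $S_x$ contains an element $\beta+Z$ with $Z\in\h_{x,-s}$. We claim that $Z_s\in\g_{x,-s}$. We may assume $s\in\frac1e\mathbb Z$. Let $\mathfrak o$ be the ring of integers of a finite extension of $k$ containing $t^s$ and the eigenvalues of $\ad Z$. The operator $A=t^s\ad Z$ preserves the filtration. By Hensel's lemma, $\mathfrak o[A]$ contains idempotents $\epsilon_c$ separating the eigenvalues of $A$ according to their residues $c$. Then $t^s\ad Z_s=\sum c\,\epsilon_c$ also preserves the filtration. As $\bar\g_x$ has trivial center, the claim follows.

Put $\beta'=\beta+Z_s$ and $\zeta=Z-Z_s$. Then $(x,\beta')$ is a datum, and $\zeta$ commutes with $\beta'$. The eigenvalues of $\ad\zeta$ have valuation $>-s$. By the Cayley-Hamilton theorem, the image $\bar\zeta\in\gr_x^{-s}$ is nilpotent. It lies in the centralizer of the $\bar\beta'_r$, which is a graded reductive subalgebra. By the graded Jacobson-Morozov theorem, if $\bar\zeta\neq0$, it belongs to an $\mathfrak{sl}_2$-triple in this subalgebra whose semisimple element has degree $0$. So there is an $F$-cocharacter $\lambda$ of $G_x$ which fixes all the $\bar\beta'_r$, and for which $\bar\zeta$ has weight $2$. If $\bar\zeta=0$, take $\lambda=0$.

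Let $z=x+\epsilon\lambda$ with $\epsilon$ small. By (1.1), $z\in\B_{\beta'}$ and $\g_{z,0}\subseteq\g_{x,0}$. Also $\zeta+\g_{x,0}\subseteq\g_{z,-s+2\epsilon}$, because $s>0$. By (4.1), $S_z$ meets $\beta'+\zeta+\g_{x,0}$. So $(z,\beta',s-2\epsilon)$ is a state, and $s$ was not minimal.
\end{proof}

The proof uses only the listed properties of the sets $S_x$. Applied to $S_x=\Gamma\beta+\g_{x,0}$, and combined with Lemma 3.2(a), it shows that $\B_\beta$ is non-empty for every polar $\beta$.

A measurable function $\phi$ on $Y$ is \emph{of type} $\dd$ if
\[
\phi(\gamma jy)=\psi_\beta(j)\phi(y),\qquad\gamma\in Q(F),\ j\in J^+(\A).
\]
For $f\in L^2(X)$, the coefficient $f_\dd=f_{J^+,\beta}$ is of type $\dd$. For $\phi$ of type $\dd$, we form the series
\begin{equation}
E\phi(y)=\sum_{\gamma\in Q(F)\bs\Gamma}\phi(\gamma y).\tag{4.2}
\end{equation}
We call $\phi$ \emph{admissible} if the same series for $|\phi|$ lies in $L^2(X)$.

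When discussing the size of $\phi$, we conjugate so that $\hat P_x\supseteq\hat B$. We then define $Y_R$ using $\hat P=\hat P_x$ and a group $N$ in the kernel of $\beta$ on $J^+$. We say that $\phi$ \emph{decays fast} if it is bounded and, for every $A$, it is $O(e^{-AR^2})$ outside $Q(F)Y_R$. Such a function is admissible. Indeed, the series for $|\phi|$ is at most $C_A\sum_Re^{-A(R-1)^2}e_R$, and $\|e_R\|\le e^{CR^2}$.

For admissible $\phi$ and $f\in L^2(X)$, unfolding gives
\begin{equation}
\langle E\phi,f\rangle=\int_{Q(F)\bs Y}\phi\bar f=\int_{Q(F)\bs Y}\phi\,\overline{f_\dd}.\tag{4.3}
\end{equation}
The second equality follows from (1.3). Here the function $c$ of \S1 may be averaged over $[J^+]$, because $Q(F)$ normalizes $J^+$. Taking for $\phi$ the function $f_\dd/|f_\dd|$, cut off outside $Q(F)J^+(\A)Y_R$, we see that $f_\dd=0$ if and only if $f$ is orthogonal to all the $E\phi$ of type $\dd$.

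Let $\dd'=(x',\beta')$ be a second datum; primes will denote the objects attached to it. For admissible $\phi$ of type $\dd$, we have $(E\phi)_{\dd'}=\sum_\gamma I_\gamma$. The sum is over $Q(F)\bs\Gamma/J'^+(F)$, it converges absolutely almost everywhere, and
\begin{equation}
I_\gamma(y)=\int_{(J'^+\cap\gamma^{-1}Q\gamma)(F)\bs J'^+(\A)}\phi(\gamma ny)\,\overline{\psi_{\beta'}(n)}\,dn .\tag{4.4}
\end{equation}

\begin{lemma}
If $I_\gamma\ne0$, then $\gamma=j\gamma_0j'$ with $j\in J(F)$, $j'\in J'(F)$ and $\gamma_0\beta'=\beta$. In that case $I_\gamma(y)=I_{\gamma_0}(j'y)$.
\end{lemma}

\begin{proof}
By (2.1), the characters $\psi_{\beta'}$ and $\psi_{\gamma^{-1}\beta}$ must agree on the adelic points of $J'^+\cap\gamma^{-1}J^+\gamma$. The annihilator of the Lie algebra of this group is $\fl'+\gamma^{-1}\fl$. So $\beta+\fl$ meets $\gamma(\beta'+\fl')$. By Lemma 3.2(a), there are $j$, $j'$ with
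\[
j(\beta+Z)=\gamma j'^{-1}(\beta'+Z'),\qquad Z\in\h_{x,0},\ Z'\in\h'_{x',0}.
\]
Taking polar parts gives $j\beta=\gamma j'^{-1}\beta'$, as required. The last assertion holds because $j'$ normalizes $J'^+$ and fixes $\psi_{\beta'}$.
\end{proof}

Let $L^2_\beta$ be the closed span of the $E\phi$, for all $x\in\B_\beta$ and all admissible $\phi$ of type $(x,\beta)$. It depends only on the conjugacy class of $\beta$. By Lemma 4.2 and (4.3), the spaces attached to different classes are orthogonal. By Proposition 4.1, no non-zero function is orthogonal to all of them. For $\beta=0$ we have $J^+=\hat U_x$ and $Q=\hat P_x$, so the $f_\dd$ are the constant terms and the $E\phi$ are the pseudo-Eisenstein series. We have proved:

\begin{theorem}
The space $L^2(X)$ is the orthogonal Hilbert sum of the $L^2_\beta$, over the $G(k)$-conjugacy classes of polar elements. The summand $L^2_0$ is the closed span of the pseudo-Eisenstein series. The sum of the other summands is the space of cusp forms.
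\end{theorem}

\section{Shahidi's Argument for General Data}

Fix a datum $\dd=(x,\beta)$, and let $\lambda$ be an $F$-cocharacter of the identity component $M^\circ$. It fixes the $\bar\beta_r$, so $(x+\epsilon\lambda,\beta)$ is again a datum. Write $J_\lambda^+$ for its group $J^+$. By (1.1) and Lemma 3.1, we have $J^+\subseteq J^+_\lambda\subseteq Q$, and $\fj_\lambda^+/\fj^+$ is the part of
\[
\q(0)/\fj^+=\Lie M\oplus W
\]
on which $\lambda$ has positive weights. The group $M$ of the new datum has as its Lie algebra the centralizer of $\lambda$ in $\Lie M$.

A locally integrable $\phi$ of type $\dd$ is \emph{cuspidal} if $\phi_{J^+_\lambda,\beta}=0$ for every $\lambda$ which is not central in $M^\circ$. The datum is \emph{elliptic} if $M^\circ$ has no non-trivial central $F$-cocharacter. For $\beta=0$, this means that $\hat P_x$ is a maximal parabolic subgroup.

\begin{lemma}
Let $x'\in\B_\beta$ with $x'\ne x$, and let $J'^+$ be attached to $(x',\beta)$. There is a non-trivial $F$-cocharacter $\lambda$ of $M^\circ$ such that $J^+_\lambda=J^+\cdot(J_\lambda^+\cap J'^+)$.
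\end{lemma}

\begin{proof}
Let $z\neq x$ be a point close to $x$ on the segment from $x$ to $x'$. Then $z\in\B_\beta$. Computing root by root in an apartment, we find $\g_{z,u+}\subseteq\g_{x,u+}+\g_{x',u+}$ for all $u$. Projecting to each $\g^r$ by Lemma 3.1 gives
\[
\fj^+\subseteq\fj^+_z\subseteq\fj^++\fj'^+ .
\]
It remains to show that $\fj^+_z=\fj^+_\lambda$ for some non-trivial $\lambda$.

Choose an integral cocharacter $\mu\ne0$ of the torus of the apartment on which every root has the same sign as on $x'-x$. Then (1.1) describes the $\g_{z,u}$ and $\g_{z,u+}$, for $u\in\frac1{2e}\mathbb Z$, in terms of the filtration of $\bar\g_x$ by the weights of $\mu$. In particular the $\bar\beta_r$ have weights $\ge0$. Regard $\mu$ as an element of $\gr^0_x$. Then each $[\bar\beta_r,\mu]$ has weights $>0$.

Let $\pi$ be the spectral projector of $\bar\g_x$ onto $\bar\h$. The operator $1-\pi$ is a polynomial without constant term in the $\ad\bar\beta_r$. Hence $\mu-\pi\mu\in\gr_x^0(\mu>0)$. It follows that $\pi\mu$ is conjugate to $\mu$ under an $F$-point of the unipotent group with Lie algebra $\gr^0_x(\mu>0)$. The corresponding conjugate $\lambda$ of the cocharacter $\mu$ defines the same filtration of $\bar\g_x$. Its derivative $\pi\mu$ lies in $\Lie M$, so $\lambda$ is a cocharacter of $M^\circ$.
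\end{proof}

The following extends Lemma 4.2 of [G].

\begin{proposition}
Let $\dd$ be elliptic, and let $\phi$ be admissible and cuspidal of type $\dd$. Then $(E\phi)_\dd=\phi$, and $(E\phi)_{\dd'}=0$ for every datum $\dd'$ not conjugate to $\dd$.
\end{proposition}

\begin{proof}
By Lemma 4.2, it suffices to consider $I_{\gamma_0}$ with $\gamma_0\beta'=\beta$. We claim that it vanishes unless $\gamma_0x'=x$. Replacing $\dd'$ by $\gamma_0\dd'$, we may assume that $\gamma_0=1$, $\beta'=\beta$ and $x'\ne x$. Take $\lambda$ as in Lemma 5.1. It is not central, since $\dd$ is elliptic. Put $N_1=J_\lambda^+\cap J'^+$. As $\phi$ transforms by $\psi_\beta$ under the normal subgroup $J^+$ of $J_\lambda^+=J^+N_1$, we have
\[
\phi_{N_1,\beta}=\phi_{J^+_\lambda,\beta}=0 .
\]
Since $N_1\subseteq J'^+\cap Q$, the integral (4.4) vanishes by (2.1). This proves the claim.

So all terms vanish unless $\dd'$ is conjugate to $\dd$. If $\dd'=\dd$, the remaining $\gamma$ lie in $J(F)\hat H_x(F)J(F)=Q(F)$. They give the single term $I_1=\phi$.
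\end{proof}

\section{Descent to Finite-Dimensional Cusp Forms}

Let $Q^\circ\subseteq Q$ be the preimage of $M^\circ$. Suppose first that $\beta\neq0$. Then $\beta$ is non-zero on $\h_{x,0+}$, so the quotient of $J$ by the kernel of $\beta$ on $J^+$ is the Heisenberg group $\mathcal H$ of $W$. By the Levi decomposition, the quotient of $Q^\circ$ by this kernel is $\mathcal H\rtimes\hat M^\circ$, with $\hat M^\circ$ acting through $Sp(W)$.

Let $\tilde M$ be the pull-back to $\hat M^\circ(\A)$ of the metaplectic double cover of $Sp(W)(\A)$. Let $\theta_\Phi$ be the theta functions on $\mathcal H(\A)\rtimes\tilde M$ with central character $\psi$, indexed by Schwartz functions $\Phi$ ([We]). They are genuine, automorphic and of moderate growth. Their restrictions to $[\mathcal H]$ are uniformly dense in the continuous functions with central character $\psi$. If $W=0$, the cover is trivial. If $\beta=0$, we take $\mathcal H=1$ and $\theta_\Phi=1$.

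Given $\lambda$, write $W=W_-\oplus W_0\oplus W_+$ according to the sign of the weights. Let $N_\lambda\subseteq\hat M^\circ$ be the unipotent group defined by the positive weights. For a function of type $\dd$, the $(J^+_\lambda,\beta)$-coefficient is the average over $[W_+\rtimes N_\lambda]$. Let $\theta^\lambda_\Phi$ be the average of $\theta_\Phi$ over $[W_+]$. The mixed model of the Weil representation shows that $\theta_\Phi^\lambda$ is left invariant under $N_\lambda(\A)$, and that $\theta_\Phi(q)=\sum_{w\in W_-(F)}\theta^\lambda_\Phi(wq)$. This has two consequences.

(i) If $\varphi$ is a genuine cuspidal function on $\hat M^\circ(F)\bs\tilde M$, then $\varphi\theta_\Phi$ is cuspidal in the sense of \S5. Indeed, its average over $[W_+\rtimes N_\lambda]$ is $\theta^\lambda_\Phi$ times a constant term of $\varphi$.

(ii) If $g$ is a continuous cuspidal function of type $\dd$ on $Q^\circ(\A)$, then
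\begin{equation}
\varphi_1(m)=\int_{[\mathcal H]}g(jm)\,\overline{\theta_\Phi(jm)}\,dj\tag{6.1}
\end{equation}
is cuspidal on $\tilde M$. To see this, unfold the sum over $W_-(F)$. This replaces $\theta_\Phi$ by $\theta_\Phi^\lambda$ and $g$ by its average over $[W_+]$. The domain becomes the quotient of $\mathcal H(\A)$ by the subgroup generated by $W_+(\A)$, $W_0(F)$ and the center. That subgroup is normalized by $N_\lambda(\A)$. Now replace $m$ by $nm$ and $j$ by $njn^{-1}$, and integrate over $n\in[N_\lambda]$. The integrand then contains the average of $g$ over $[W_+\rtimes N_\lambda]$, which is zero.

Rapid decay in the usual sense is too weak to overcome the factor $e^{CR^2}$ in Lemma 1.2. As in the appendix of [GMP], we therefore follow the constants in the classical proof ([MW], I.2.10). A bounded function on $\hat M^\circ(F)\bs\tilde M$ \emph{decays fast} if, for every $A$, it is $O(e^{-AR^2})$ outside the image of $\{|m|\le R\}$.

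\begin{lemma}
Let $\varphi_1\ne0$ be a continuous genuine cuspidal function on $\hat M^\circ(F)\bs\tilde M$ with $|\varphi_1(m)|\le e^{C(1+|m|)^2}$. Then $\int\varphi\,\overline{\varphi_1}\neq0$ for some continuous genuine cuspidal function $\varphi$ which decays fast.
\end{lemma}

\begin{proof}
Choose a compactly supported function $\alpha$ on $\tilde M$, locally constant at the finite places and of Gevrey class $2$ at the infinite ones, such that $\varphi_2=\varphi_1*\alpha\neq0$. For $Z$ in the archimedean Lie algebra, the right derivatives satisfy
\[
|Z^n\varphi_2(m)|\le(C\|Z\|)^n\,n!^2\,e^{C(1+|m|)^2}.
\]
Let $m$ lie in a Siegel set, with split component $a$. Let $\alpha_i$ be a simple root, and let $V$ be the radical of the corresponding maximal parabolic subgroup. Filter $V$ by normal $\mathbb Q$-subgroups $V_j$, with one-dimensional quotients spanned by elements $Z_j$. Let $\varphi^j$ be the average of $\varphi_2$ over $[V_j]$. By cuspidality, $\varphi_2=\sum_j(\varphi^{j-1}-\varphi^j)$.

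The function $u\mapsto(\varphi^{j-1}-\varphi^j)(\exp(uZ_j)m)$ of a real variable has mean zero, and its period is bounded independently of $m$. So it is at most $C^n$ times the supremum of its $n$-th derivative. That derivative is a right derivative of $\varphi^{j-1}$ along $\operatorname{Ad}(m^{-1})Z_j$, a vector of norm at most $Ca^{-\alpha_i}$. Thus
\[
|\varphi_2(m)|\le(Ca^{-\alpha_i})^n\,n!^2\,e^{C(1+|m|)^2}.
\]
Taking $n$ close to $(a^{\alpha_i}/C)^{1/2}$ gives
\[
|\varphi_2(m)|\le\exp\big(-c\,a^{\alpha_i/2}+C(1+|m|)^2\big),\qquad c>0 .
\]

Let $\chi\ge0$ be a continuous, compactly supported function of the absolute values of the rational characters of $\hat M^\circ$, with $\chi\varphi_2\neq0$. On its support in the Siegel set, $|m|\le C(1+\max_i|\log a^{\alpha_i}|)$. So $\chi\varphi_2$ is cuspidal and decays fast. The same holds for its image $\varphi$ under the adjoint of convolution by $\alpha$. Finally, $\int\varphi\,\overline{\varphi_1}=\int\chi|\varphi_2|^2>0$.
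\end{proof}

With $\hat P=\hat P_x$ and $N$ as in \S4, put $\mathsf Q=Q^\circ/N\subseteq\mathsf P$. Let $\varphi$ be a continuous genuine cuspidal function on $\hat M^\circ(F)\bs\tilde M$ which decays fast. Let $b$ be a continuous, compactly supported function on $\mathsf P(\A)/K_P$. Using left Haar measure, define
\begin{equation}
\phi(py_0)=\sum_{\gamma\in Q^\circ(F)\bs Q(F)}\ \int_{\mathsf Q(\A)}(\varphi\theta_\Phi)(q)\,b(q^{-1}\gamma p)\,dq .\tag{6.2}
\end{equation}
The sum is finite. The function $\phi$ is of type $\dd$, and it is cuspidal by (i). It decays fast, because $b$ has compact support, $\theta_\Phi$ has moderate growth, and the unipotent radical of $\mathsf Q$ has compact adelic quotient. In particular $\phi$ is admissible and square integrable on $Q(F)\bs Y$.

\begin{lemma}
Let $g\neq0$ be cuspidal of type $\dd$, with $\int_{N(F)\bs Y_R}|g|\le e^{CR^2}$ for all $R\ge1$. Then $\int_{Q(F)\bs Y}\phi\bar g\neq0$ for some $\phi$ of the form \emph{(6.2)}.
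\end{lemma}

\begin{proof}
Regard $g$ as a function on $\mathsf P(\A)$. By (1.4), our measure is a left Haar measure $dp$ times a positive character which is trivial on rational points. We absorb this character into $g$. For $b$ as above put
\[
g_b(p)=\int_{\mathsf P(\A)}g(pp')\,\overline{b(p')}\,dp' .
\]
This function is continuous, cuspidal, and at most $e^{C(1+|p|)^2}$. Choose $b$ with $g_b(1)\ne0$. Then choose $\Phi$ so that the function $\varphi_1$ obtained from $g_b$ by (6.1) is non-zero. By (ii), Lemma 6.1 applies to $\varphi_1$ and gives a function $\varphi$. After multiplying $\varphi$ by a modular character, we have
\[
0\ne\int_{[\mathsf Q]}(\varphi\theta_\Phi)(q)\,\overline{g_b(q)}\,dq=\int_{\mathsf Q(F)\bs\mathsf P(\A)}\overline{g(p)}\int_{\mathsf Q(\A)}(\varphi\theta_\Phi)(q)\,b(q^{-1}p)\,dq\,dp .
\]
The integrals converge absolutely by fast decay. The right side is a positive multiple of $\int_{Q(F)\bs Y}\phi\bar g$.
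\end{proof}

Let $\mathcal V_\dd$ be the Hilbert space of cuspidal functions of type $\dd$ which are square integrable on $Q(F)\bs Y$. Its elements satisfy the growth condition of Lemma 6.2, so the functions (6.2) span a dense subspace. Thus $\mathcal V_\dd$ is a finite-dimensional object in the following sense: it is obtained by inducing to $\mathsf P(\A)$ the product of the cuspidal spectrum of $\tilde M$ and the Weil representation, and then taking invariants under $K_P$ and the finite group $Q(F)/Q^\circ(F)$.

\begin{theorem}
\emph{(a)} For every polar $\beta$, the space $L^2_\beta$ is the closed span of the series $E\phi$, where $x\in\B_\beta$ and $\phi$ is attached by \emph{(6.2)} to a cuspidal function on $\tilde M$.

\emph{(b)} If $\dd$ is elliptic, $E$ extends to an isometry of $\mathcal V_\dd$ onto a closed subspace of $L^2_\beta$. Its inverse is $f\mapsto f_\dd$. This subspace is orthogonal to all series attached to data not conjugate to $\dd$.

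\emph{(c)} The orthogonal sum of the subspaces in \emph{(b)}, over the conjugacy classes of elliptic data, consists exactly of those $f\in L^2(X)$ whose coefficients at all non-elliptic data vanish. For such $f$,
\[
f=\sum_\dd E(f_\dd),\qquad\|f\|^2=\sum_\dd\|f_\dd\|^2 .
\]
\end{theorem}

\begin{proof}
(a) Let $f\in L^2_\beta$ be non-zero. By (4.3), $f_{(x,\beta)}\neq0$ for some $x$. Choose such an $x$ with $\dim M$ minimal, and put $\dd=(x,\beta)$. If $\lambda$ is not central, the datum $(x+\epsilon\lambda,\beta)$ has a group $M$ of smaller dimension. So
\[
(f_\dd)_{J^+_\lambda,\beta}=f_{J^+_\lambda,\beta}=0,
\]
and $f_\dd$ is cuspidal. By (1.5) and the compactness of $[J^+]$, it satisfies the growth condition of Lemma 6.2. That lemma and (4.3) give a function (6.2) with $\langle E\phi,f\rangle\ne0$.

(b) Let $\phi$, $\phi'$ be linear combinations of functions (6.2). By (4.3) and Proposition 5.2,
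\[
\langle E\phi',E\phi\rangle=\int_{Q(F)\bs Y}\phi'\,\overline{(E\phi)_\dd}=\int_{Q(F)\bs Y}\phi'\bar\phi .
\]
These functions are dense in $\mathcal V_\dd$, so $E$ extends to an isometry. By (1.5), the two conclusions of Proposition 5.2 pass to the limit. They give the remaining assertions.

(c) Elements of the sum have vanishing coefficients at non-elliptic data, by Proposition 5.2. Conversely, let $f$ have this property, and subtract its projection to the sum. What remains is orthogonal to all the series in (a), for all $\beta$. It is therefore zero by Theorem 4.3. The two formulas follow from (b).
\end{proof}

\section{Examples, and What Remains Open}

\begin{corollary}
Suppose that $M^\circ$ is anisotropic. Then $f\mapsto f_\dd$ is an isometry of $L^2_\beta$ onto the space of all square integrable functions of type $\dd$. Moreover, $L^2_{n\beta}\neq0$ for some positive integer $n$.
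\end{corollary}

\begin{proof}
By Lemma 5.1, $\B_\beta=\{x\}$. The cuspidality condition is empty, so the first assertion follows from Theorem 6.3.

Replacing $\beta$ by $n\beta$ does not change $J^+$ or $Q$. It raises the character $\gamma j\mapsto\psi_\beta(j)$ of $Q(F)J^+(\A)$ to the $n$-th power. Modulo $N(\A)$, this group acts properly on $\mathsf P(\A)/K_P$, and the stabilizer of $y_0$ is profinite. Choose $n$ so that the $n$-th power of the character is trivial on this stabilizer. Averaging a bump function at $y_0$ against that character gives a non-zero, compactly supported function of type $(x,n\beta)$.
\end{proof}

\emph{Stable vectors.} Let $x$ lie in the standard apartment, let $r>0$, and let $\bar\beta\in\gr_x^{-r}$ be semisimple with finite stabilizer in $G_x$ (compare [RY]). Its homogeneous lift $\beta$ is conjugate over $\bar k$ to $t^{-r}\bar\beta$, so it is polar. Here $M$ is finite, and Corollary 7.1 applies.

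For example, take for $x$ the point at which all simple affine roots are equal, and for $\beta$ the sum of the negative simple root vectors. This element is regular semisimple ([Ko]), $M$ is the center of $G$, and $J^+=\hat U$. So \emph{for every $G$, the Poincar\'e series of a non-degenerate Whittaker function is a cusp form with the same norm, and there are non-zero cusp forms of this kind}.

For the parabolic subgroup of affine $E_6$ studied in [G], the group $G_x$ is isogenous to $SL_3\times SL_3\times SL_3$, and $\gr_x^{-1/3}$ is $F^3\otimes F^3\otimes F^3$. Its stable vectors determine curves of genus one ([BH]). Each of them, after scaling, gives a non-zero space of cusp forms.

\emph{Centralizers in $G$.} Let $x$ be the origin, and let $\beta=t^{-1}Z$ with $Z\ne0$ a semisimple element of the Lie algebra of $G$ over $F$. Then $J^+=\hat U_x$, $W=0$, and $M$ is the centralizer of $Z$ in $G$. If the connected center of $M$ is anisotropic, Theorem 6.3(b) carries cusp forms on $M$ isometrically to cusp forms on $\hat G$. Every anisotropic maximal torus of $G$ occurs in this way, whatever the Galois group of its splitting field.

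\emph{What remains open.} For non-elliptic data we have generators, their series converge in $L^2(X)$, and their inner products are given by (4.3), (4.4) and Lemma 4.2. These series are the analogues of Eisenstein series induced from non-maximal parabolic subgroups. We have not carried out the residue calculus which would give their Plancherel measure. Nor do our results continue any new $L$-function. All the integrals used here are over quotients of pro-unipotent subgroups of upper triangular parabolic subgroups. The lower triangular constant terms of Braverman and Kazhdan, discussed in \S5 of [G], lie outside this method.

\section{Bibliography}

\noindent[Ad] J. D. Adler, Refined anisotropic $K$-types and supercuspidal representations, Pacific J. Math. \textbf{185} (1998), 1--32.

\noindent[BH] M. Bhargava and W. Ho, Coregular spaces and genus one curves, Camb. J. Math. \textbf{4} (2016), 1--119.

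\noindent[BKP] A. Braverman, D. Kazhdan and A. Polishchuk, Automorphic functions for nilpotent extensions of curves over finite fields, arXiv:2303.16259.

\noindent[BS] C. L. Bremer and D. S. Sage, A theory of minimal $K$-types for flat $G$-bundles, arXiv:1306.3176.

\noindent[Di] J. Dixmier, Enveloping algebras, North-Holland, Amsterdam (1977).

\noindent[Fi] J. Fintzen, Types for tame $p$-adic groups, Ann. of Math. \textbf{193} (2021), 303--346.

\noindent[Fo] J. Fox, Adeles and the spectrum of compact nilmanifolds, Pacific J. Math. \textbf{140} (1989), 233--250.

\noindent[LG] H. Garland, The arithmetic theory of loop groups, Publ. Math. IH\'ES \textbf{52} (1980), 5--136.

\noindent[R] H. Garland, Certain Eisenstein series on loop groups: convergence and the constant term, in Algebraic Groups and Arithmetic, Tata Institute, Mumbai (2004), 275--319.

\noindent[AC] H. Garland, Absolute convergence of Eisenstein series on loop groups, Duke Math. J. \textbf{135} (2006), 203--260.

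\noindent[MS] H. Garland, Eisenstein series on loop groups: Maass-Selberg relations 2 and 3, Amer. J. Math. \textbf{129} (2007), 723--784 and 1277--1353.

\noindent[G] H. Garland, On extending the Langlands-Shahidi method to arithmetic quotients of loop groups, Contemp. Math. \textbf{557} (2011), 151--167; arXiv:1009.4507.

\noindent[GMP] H. Garland, S. D. Miller and M. M. Patnaik, Entirety of cuspidal Eisenstein series on loop groups, Amer. J. Math. \textbf{139} (2017), 461--512.

\noindent[Ki] J.-L. Kim, Supercuspidal representations: an exhaustion theorem, J. Amer. Math. Soc. \textbf{20} (2007), 273--320.

\noindent[KM] J.-L. Kim and F. Murnaghan, Character expansions and unrefined minimal $K$-types, Amer. J. Math. \textbf{125} (2003), 1199--1234.

\noindent[Ko] B. Kostant, The principal three-dimensional subgroup and the Betti numbers of a complex simple Lie group, Amer. J. Math. \textbf{81} (1959), 973--1032.

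\noindent[L] R. P. Langlands, On the functional equations satisfied by Eisenstein series, Lecture Notes in Math. \textbf{544}, Springer (1976).

\noindent[Li] D. Liu, Eisenstein series on loop groups, Trans. Amer. Math. Soc. \textbf{367} (2015), 2079--2135.

\noindent[LZ] D. Liu and Y. Zhu, Theta lifting for loop groups, arXiv:1808.05005.

\noindent[MW] C. M\oe glin and J.-L. Waldspurger, Spectral decomposition and Eisenstein series, Cambridge University Press (1995).

\noindent[Mo] C. C. Moore, Decomposition of unitary representations defined by discrete subgroups of nilpotent groups, Ann. of Math. \textbf{82} (1965), 146--182.

\noindent[MP] A. Moy and G. Prasad, Unrefined minimal $K$-types for $p$-adic groups, Invent. Math. \textbf{116} (1994), 393--408.

\noindent[NY] B. C. Ng\^o and Z. Yun, Character sheaves on loop Lie algebras: polar partition, arXiv:2506.14584.

\noindent[RY] M. Reeder and J.-K. Yu, Epipelagic representations and invariant theory, J. Amer. Math. Soc. \textbf{27} (2014), 437--477.

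\noindent[S] F. Shahidi, Infinite dimensional groups and automorphic $L$-functions, Pure Appl. Math. Q. \textbf{1} (2005), 683--699.

\noindent[We] A. Weil, Sur certains groupes d'op\'erateurs unitaires, Acta Math. \textbf{111} (1964), 143--211.

\noindent[Wo] K. F. Wong, Automorphic functions for square-zero extensions of curves over finite fields, arXiv:2608.02514.

\noindent[Ya] D. Yang, Categorical Moy-Prasad theory, arXiv:2104.12917.

\noindent[Yu] J.-K. Yu, Construction of tame supercuspidal representations, J. Amer. Math. Soc. \textbf{14} (2001), 579--622.

\end{document}
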